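# Every heterodimensional cycle is a limit of robust cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a diffeomorphism with a heterodimensional cycle of arbitrary co-index is a $C^1$-limit of diffeomorphisms with robust heterodimensional cycles. Every pair of consecutive intermediate indices occurs. For co-index one this is a theorem of Bonatti and Díaz, whose proof takes place in a small neighbourhood of the cycle. We show that this local statement is false in every higher co-index. Our proof uses the global geometry of the heteroclinic set instead. We also prove $C^r$ versions, for all $r\le\infty$, under additional hypotheses.

## 1. Introduction

Let $M$ be a closed manifold of dimension $d$. The *index* of a transitive hyperbolic set is the dimension of its unstable bundle. Two such sets, of indices $u<v$, form a *heterodimensional cycle of type* $(u,v)$ if the unstable manifold of each meets the stable manifold of the other. The *co-index* is $c=v-u$. The cycle is *robust* if the continuations of the two sets form a cycle for every $C^1$-close diffeomorphism.

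Palis [P] conjectured that heterodimensional cycles and homoclinic tangencies are the only obstructions to hyperbolicity. Bonatti and Díaz proposed a stronger version with robust cycles [BD2, Bo]. A basic question links the two versions: **is every heterodimensional cycle a limit of robust ones?** The best previous results are as follows.

* For co-index one the answer is yes. Bonatti and Díaz [BD2] proved this in the $C^1$ topology, using blenders [BD1]. Li and Turaev [LT] proved it in every regularity.
* Barrientos, Ki and Raibekas [BKR], following Nassiri and Pujals [NP], constructed robust cycles of any co-index. They start from the product of a horseshoe with the identity, rather than from a cycle.
* For co-index two, cycles with non-real central multipliers were studied in the $C^1$ topology in [K]. Barrientos, Díaz, Ki, Lizana and Pérez [BDKLP] treated *non-escaping* cycles, also in the $C^1$ topology, and obtained robust cycles of co-indices one and two. They assume a dominated splitting and heteroclinic orbits in both strong invariant manifolds. They identify the loss of recurrence along central directions as the difficulty in higher co-index.

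We answer the question with no assumption on the cycle.

**Theorem A.** *Let $f\in\mathrm{Diff}^1(M)$ have a heterodimensional cycle of type $(u,v)$. For every integer $p$ with $u<p\le v$, the diffeomorphism $f$ is a $C^1$-limit of diffeomorphisms with a robust cycle of type $(p-1,p)$.*

**Corollary.** *In $\mathrm{Diff}^1(M)$, the diffeomorphisms with a heterodimensional cycle and those with a robust cycle of co-index one have the same closure. In particular, the $C^1$ Palis conjecture is equivalent to its version in which the heterodimensional cycles are required to be robust.*

A cycle between periodic orbits consists of four orbits, two periodic and two heteroclinic. In co-index one, robust cycles appear in any neighbourhood of these orbits. This fails in higher co-index.

**Theorem B.** *Let $c\ge2$ and $d=c+2$. There are a diffeomorphism $f$ with a cycle of co-index $c$ between fixed points $P,Q$, a neighbourhood $U$ of its four orbits, and a $C^1$-neighbourhood $\mathcal U$ of $f$ with the following property. For $g\in\mathcal U$, every heterodimensional cycle contained in $U$ is between the continuations $P_g$ and $Q_g$. In particular, no cycle in $U$ is robust.*

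For the third result, call the unstable multipliers of least modulus *leading*.

**Theorem C.** *Let $1\le r\le\infty$, and let $f\in\mathrm{Diff}^r(M)$ have a cycle between periodic orbits $P,Q$ of indices $u<v$. Suppose that one of the following holds for $f$, or for $f^{-1}$ with $P$ and $Q$ exchanged.*

(a) *The $c$-dimensional manifold of orbits along which $W^u(Q)$ meets $W^s(P)$ transversally has a compact component.*

(b) *$Q$ has a single, simple leading multiplier, and the corresponding strong unstable manifold meets $W^s(P)$.*

(c) *$c=2$ and $Q$ has a non-real leading multiplier.*

*Then $f$ is a $C^r$-limit of diffeomorphisms with robust heterodimensional cycles.*

Case (b) includes all non-escaping cycles. We do not settle the unrestricted problem for $r\ge2$, and the robust cycles we construct have co-index one.

**Idea of the proof.** Intersect a $p$-dimensional strong unstable leaf in $W^u(Q)$ with a $(d-p+1)$-dimensional strong stable leaf in $W^s(P)$. This gives a curve of heteroclinic points, and the $p$-th coordinates at $P$ and at $Q$ map it to a plane. We show that a double point, or three points forming a suitable axis-parallel right angle, produces a robust cycle. If the curve is closed, the Jordan curve theorem supplies these points. If it is unbounded, we obtain them from its ends, using the connecting lemma.

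## 2. Preliminaries

### Results used

**(BD)** [BD2, Theorem 2.4]; see also [BDK, Proposition 3.4]. *Suppose a periodic orbit has exactly one multiplier of modulus one, $p-1\ge1$ expanding multipliers and $d-p\ge1$ contracting ones. Suppose its strong stable and strong unstable manifolds meet outside the orbit. Then the diffeomorphism is a $C^1$-limit of diffeomorphisms with a robust cycle of type $(p-1,p)$.*

The type is given by their construction. The neutral orbit is split into two saddles, and the cycle joins one of them to a blender containing the other.

**(CL) Connecting lemma** [H, WX]. *Let $z$ be a non-periodic point of $f$ and let $\mathcal U$ be a $C^1$-neighbourhood of $f$. There are $L\ge1$ and $\rho>1$ such that the following holds for all small $\delta$. Put $\Delta=\bigcup_{i=0}^Lf^i(B(z,\delta))$. If $z_1,z_2\notin\Delta$, and the forward orbit of $z_1$ and the backward orbit of $z_2$ meet $B(z,\delta/\rho)$, then some $g\in\mathcal U$ with $g=f$ outside $\Delta$ has $z_2$ on the forward orbit of $z_1$.*

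**(LT)** [LT, Theorem A]. *A $C^r$ diffeomorphism with a cycle of co-index one is a $C^r$-limit of diffeomorphisms with robust cycles.*

### Restoring a cycle

Choose a point on a connecting orbit, and a small ball that meets the hyperbolic sets and the two connecting orbits only at that point. After a small perturbation of $f$, the two invariant manifolds still pass close to the point. A small translation supported in the ball restores the connection. This works in every $C^r$ topology. It also works if the hyperbolic sets are replaced by periodic orbits approximating them, which exist by shadowing.

We may therefore make preliminary perturbations without losing the cycle. We may also assume that it joins two periodic orbits, inside any given neighbourhood of the original cycle.

### Charts and connections

Let $P,Q$ be periodic points of indices $u<v$, chosen in their orbits so that there is a point $o\in W^u(P)\cap W^s(Q)$. Then $1\le u<v\le d-1$. Let $K$ be the closure of the orbit of $o$.

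Suppose the first return maps at $P$ and $Q$ are linear in local charts $\varphi_P,\varphi_Q:(\mathbb R^d,0)\to M$, with the unstable coordinates listed first. Fix a common multiple $\ell$ of the periods, and let $A,B$ be the linear maps representing $f^\ell$ at $P,Q$.

The formula $\varphi_P=f^{-k\ell}\varphi_PA^k$ extends $\varphi_P$ as a germ of diffeomorphism along $E^s_P\cup E^u_P$. The extension parametrizes $W^s(P)$ and $W^u(P)$. If $t$ and $A^mt$ stay bounded and $m$ is large, then $t$ is close to $E^s_P$, $A^mt$ is close to $E^u_P$, and
$$f^{m\ell}\varphi_P(t)=\varphi_P(A^mt).\tag{1}$$
The same holds at $Q$.

Write $o=\varphi_P(o^-)=\varphi_Q(o^+)$, with $o^-\in E^u_P$ and $o^+\in E^s_Q$. The *transition* along $o$ is the germ $S=\varphi_Q^{-1}\varphi_P$ at $o^-$.

A *connection* is a pair $h=(x,y)\in E^s_P\times E^u_Q$ such that
$$\varphi_P(x)=f^N\varphi_Q(y)$$
for some integer $N=N(h)$, which is then unique. It represents an orbit from $Q$ to $P$. Its *transition* is the germ $T_h=\varphi_P^{-1}f^N\varphi_Q$ at $y$. The pairs $(A^ix,B^jy)$, for $i,j\in\mathbb Z$, are also connections. We call them the *shifts* of $h$. Their transitions are $A^iT_hB^{-j}$.

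## 3. Proof of Theorem A

Call $f$ *prepared* if it has a cycle and charts as above, with
$$A=\operatorname{diag}(a_1\ge\dots\ge a_d>0),\qquad B=\operatorname{diag}(b_1\ge\dots\ge b_d>0).$$
Every diffeomorphism with a cycle is a $C^1$-limit of prepared ones. Indeed, make the first return maps locally linear and semisimple, with eigenvalues whose arguments lie in $\pi\mathbb Q$. Then choose $\ell$ suitably and restore the cycle.

Fix $p$ with $u<p\le v$. For $h=(x,y)\in\mathbb R^d\times\mathbb R^d$ put
$$\Pi(h)=(x_1,\dots,x_{p-1},y_{p+1},\dots,y_d),\qquad X(h)=x_p,\qquad Y(h)=y_p.$$
A *corner* is a triple $(h_0,h_1,h_2)$ with $Y(h_1)=Y(h_0)$ and $X(h_2)=X(h_0)$ whose *slope*
$$\sigma=\frac{Y(h_2)-Y(h_0)}{X(h_1)-X(h_0)}$$
is defined and nonzero.

**Definition.** A prepared diffeomorphism is *rich* if, for some choice of such charts, there is a finite set $F$ of connections satisfying the following conditions.

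1. $\Pi$ is constant on $F$.
2. Two elements of $F$ that represent the same orbit are shifts of each other.
3. Either $(X,Y)$ is not injective on $F$, or $F$ contains corners with slopes of both signs.

Reversing time and the order of the coordinates exchanges $P$ with $Q$, $x$ with $y$, and $p$ with $d+1-p$. This preserves richness.

We first show that richness yields robust cycles, and then that it can always be achieved.

### 3.1. Rich diffeomorphisms yield robust cycles

We use affine models, as in [BDPR, BD2].

**Lemma 1.** *Consider the transition along one heteroclinic orbit of a prepared diffeomorphism. Suppose its derivative $T$ has nonzero leading principal minors. Write $T=L_0D_0U_0$, with $L_0$ lower unitriangular, $D_0$ diagonal and $U_0$ upper unitriangular. Let $D$ be any diagonal matrix with the same signs as $D_0$.*

*Then an arbitrarily $C^1$-small perturbation makes the transition an affine germ with linear part $D$. The perturbation preserves the orbit and is supported in arbitrarily small balls about finitely many of its points.*

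*Proof.* Consider a connection $(x,y)$; the argument for $o$ is the same. Any lower triangular matrix $L$ with positive diagonal is a product of finitely many such matrices $L_i$, each as close to $I$ as we wish. Since the $a_j$ are non-increasing, $A^iL_iA^{-i}$ is entrywise at least as close to $I$ as $L_i$, for $i\ge0$.

At successive points $\varphi_P(A^ix)$, with $i$ large, compose $f$ with a local diffeomorphism that fixes the point and has derivative $A^iL_iA^{-i}$. As in Franks' lemma [F], this is $C^1$-small however small the supports are. It replaces $T$ by $LT$.

Likewise, inserting $B^{-i}U_iB^i$ at the points $\varphi_Q(B^{-i}y)$ replaces $T$ by $TU$, for any upper triangular $U$ with positive diagonal. Take $L=DD_0^{-1}L_0^{-1}$ and $U=U_0^{-1}$. Finally, replace the transition by its affine part on a very small ball. ∎

**Proposition 2.** *A rich diffeomorphism is a $C^1$-limit of diffeomorphisms with a robust cycle of type $(p-1,p)$.*

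*Proof.* **Step 1: the central relation.** Perturb derivatives, keeping the orbits, so that the leading principal minors of $DS$ and of all $DT_h$, $h\in F$, are nonzero. Let $\epsilon$ be the sign of the $p$-th entry of the diagonal factor of $DS$.

If distinct $h_0,h_1\in F$ have the same $(X,Y)$, put $\sigma=\epsilon$. Otherwise choose a corner $(h_0,h_1,h_2)$ whose slope $\sigma$ has sign $\epsilon$. Put $\tau=Y(h_0)-\sigma X(h_0)$, and write
$$h\to h'\quad\text{if}\quad Y(h')=\sigma X(h)+\tau.$$
Then $h_0\to h_0$. In the two cases we also have, respectively,
$$h_0\to h_1\to h_0\qquad\text{or}\qquad h_0\to h_1\to h_2\to h_0.\tag{2}$$

**Step 2: the transitions from $Q$ to $P$.** Apply Lemma 1 once to each orbit represented in $F$. By condition 2, all $T_h$, $h\in F$, become affine with diagonal linear part. Choose the $p$-th entry of $DT_{h_0}$ to have modulus $1/|\sigma|$.

Let $V_h$ be the closed cube of radius $\delta$ about $y(h)$. Fix $\delta$ so small that:

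* $\varphi_Q$ embeds $V_h$, and $f^{N(h)}\varphi_Q=\varphi_PT_h$ on $V_h$;
* the sets $f^i\varphi_Q(V_h)$, for $|i|\le|N(h)|$, are disjoint from $K$;
* cubes with different centres are disjoint.

All further perturbations are supported in small balls about finitely many points of the orbit of $o$. We take these balls disjoint from the sets $f^i\varphi_Q(V_h)$ just listed. We also take them disjoint from the closures of the forward orbits of $\varphi_P(E^s_P\cap T_hV_h)$ and of the backward orbits of $\varphi_Q(E^u_Q\cap V_h)$. This is possible because these compact sets miss the orbit of $o$. The transitions on $V_h$ are then unaffected, and so are the charts near $E^s_P\cap T_hV_h$ and $E^u_Q\cap V_h$.

**Step 3: the transition from $P$ to $Q$.** Let $\kappa$ be a large number. By Lemma 1 we may assume
$$S(t)=o^++D(t-o^-)$$
near $o^-$, where $D$ is diagonal and
$$|D_j|=\kappa\ \ (j<p),\qquad D_p=\sigma,\qquad |D_j|=1/\kappa\ \ (j>p).$$
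Since $a_p<1<b_p$, there are $m,n\to\infty$ with $a_p^mb_p^n\to1$. Let $D'$ be $D$ with its $p$-th entry replaced by $\sigma a_p^{-m}b_p^{-n}$.

Write the value of $\Pi$ on $F$ as $(\alpha_1,\dots,\alpha_{p-1},\beta_{p+1},\dots,\beta_d)$. Note that $\alpha_j=0$ for $j\le u$ and $\beta_j=0$ for $j>v$. Define $\mu\in\mathbb R^d$ by
$$\mu_j=-D_ja_j^m\alpha_j\ \ (j<p),\qquad \mu_p=b_p^{-n}\tau,\qquad \mu_j=b_j^{-n}\beta_j\ \ (j>p).$$
Then $D'\to D$ and $\mu\to0$. Hence there are diffeomorphisms $g$, tending to $f$ and differing from it only near one point of the orbit of $o$, for which $S$ is replaced by
$$S'(t)=o^++\mu+D'(t-o^-)$$
on a fixed neighbourhood of $o^-$.

The affine map $G=B^nS'A^m$ acts coordinatewise. Put $\kappa_j=D_ja_j^mb_j^n$. Then
$$
\begin{aligned}
G_j^{-1}(t)&=a_j^{-m}o^-_j+t/\kappa_j &&(j\le u),\\
G_j^{-1}(t)&=\alpha_j+t/\kappa_j &&(u<j<p),\\
G_p(t)&=\sigma t+\tau,\\
G_j(t)&=\beta_j+\kappa_jt &&(p<j\le v),\\
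G_j(t)&=b_j^no_j^++\kappa_jt &&(j>v).
\end{aligned}
$$
For large $m,n$ we have $|\kappa_j|\ge\kappa/2$ for $j<p$, and $|\kappa_j|\le2/\kappa$ for $j>p$. So if $\kappa$ is large, and then $m,n$ are large, the following hold for all $h,h'\in F$.

* For $j>p$, the map $(GT_h)_j$ contracts the $j$-th side of $V_h$ into the interior of the $j$-th side of $V_{h'}$.
* For $j<p$, the map $(GT_h)_j^{-1}$ contracts the $j$-th side of $V_{h'}$ into the interior of the $j$-th side of $V_h$.

These affine maps describe true orbits. Suppose $t\in V_h$ and $t'=GT_ht\in V_{h'}$. The stable coordinates of $A^mT_ht$ tend to zero. By the first formula above, its unstable coordinates tend to those of $o^-$. Thus
$$A^mT_ht\to o^-\quad\text{uniformly}.\tag{3}$$
For large $m,n$, formula (1) now gives $g^{N(h)+(m+n)\ell}\varphi_Q(t)=\varphi_Q(t')$.

**Step 4: the strong homoclinic orbit.** Let $(h^k)_{k\in\mathbb Z}$ be a sequence in $F$ with $h^k\to h^{k+1}$ for all $k$. There is a unique sequence $t^k\in V_{h^k}$ with
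$$t^{k+1}=GT_{h^k}t^k,\qquad t^k_p=Y(h^k).$$
Indeed, the equation for the $p$-th coordinate is the relation $h^k\to h^{k+1}$. The contractions above determine the coordinates $j>p$ from the past, and the coordinates $j<p$ from the future.

The constant sequence $h_0$ gives a periodic point $\varphi_Q(t^*)$ with local return map $GT_{h_0}$. It has $p-1$ expanding multipliers, one multiplier $\pm1$, and $d-p$ contracting multipliers.

Now insert the loop (2) once into the constant sequence, with $h^0=h_1$. Then $t^k-t^*$ lies in the expanding subspace for $k<0$ and in the contracting subspace for $k\ge2$. It tends to zero in both directions. So this orbit lies in both strong invariant manifolds of the periodic orbit.

It remains to check that it is not the periodic orbit itself. If it were, then $t^k=t^*$ for very negative $k$, and hence $t^0=t^*$. The cubes $V_{h_0}$ and $V_{h_1}$ would meet, so $y(h_1)=y(h_0)$. By condition 2, $T_{h_1}=A^iT_{h_0}$ for some $i\ne0$. By (3), both $A^mT_{h_0}t^*$ and its image under $A^i$ would be arbitrarily close to $o^-$. This is impossible, since $A^io^-\ne o^-$.

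The proposition now follows from (BD). ∎

### 3.2. Richness can always be achieved

We write $y_{>p}$ for $(y_{p+1},\dots,y_d)$, and similarly for other ranges of indices.

**Lemma 3.** *A prepared diffeomorphism is rich if it has a connection $h=(x,y)$ with $y_{\ge p}=0$, or with $x_{\le p}=0$, or with $\Pi(h)=0$.*

*Proof.* If $y_{\ge p}=0$, then $(x,y)$ and $(x,By)$ are distinct and have the same $(\Pi,X,Y)$. The second case is symmetric.

In the third case we may assume $X(h)\ne0$ and $Y(h)\ne0$. The two triples
$$(x,y),\quad (Ax,y),\quad (x,B^{\pm1}y)$$
are then corners with slopes of opposite signs, and $\Pi$ vanishes on them. ∎

For a connection $h$, let $Z(h)$ be the set of connections with the same $N$ and the same $\Pi$ as $h$. It is closed in $E^s_P\times E^u_Q$. Let $\Gamma(h)$ be its connected component containing $h$.

**Lemma 4.** *Let $f$ be prepared, and suppose that $f$ is not in the $C^1$-closure of the rich diffeomorphisms. Then, for every connection $h$:*

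(i) *distinct points of $Z(h)$ represent distinct orbits;*

(ii) *$\Gamma(h)$ is unbounded.*

*Proof.* (i) Suppose that $(x,y)\ne(x',y')$ in $Z(h)$ represent the same orbit. They have the same $N$, so $x'=\hat Ax$ and $y'=\hat By$, where $\hat A,\hat B$ represent $f^j$ for some nonzero common multiple $j$ of the periods. The linear map $\hat B$ preserves the eigenspaces of $B$ and does not have the eigenvalue $1$.

Since $y'_{>p}=y_{>p}$, the component of $y$ vanishes in every eigenspace of $B$ whose coordinate indices all exceed $p$. At most one eigenspace contains both the $p$-th and the $(p+1)$-st basis vectors. Change its basis so that the component of $y$ in it is a multiple of its first basis vector. This leaves $B$ unchanged and gives $y_{>p}=0$.

In the same way we obtain $x_{<p}=0$. By Lemma 3, $f$ is rich, a contradiction.

(ii) Take $h'\in Z(h)$. Near $h'$, the set $Z(h)$ is a level set of $\Pi$ on the $d$-dimensional graph $\{(T_{h'}t,t)\}$. Indeed, fixing $\Pi$ already forces $x\in E^s_P$ and $y\in E^u_Q$. Let $E$ be the kernel of $d\Pi$ on the tangent space of this graph at $h'$. Then $\dim E\ge1$.

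We claim that $\dim E=1$ and that $(X,Y)$ is injective on $E$. By an arbitrarily $C^1$-small perturbation we can replace $T_{h'}$ locally by its affine part. The perturbed map has a small disc of connections in $h'+E$, representing distinct orbits and having the same $\Pi$. If $(X,Y)$ is not injective on $E$, this map is rich. If $(X,Y)$ is injective and $\dim E\ge2$, the disc projects onto an open subset of the plane. It then contains corners of both signs, and again the perturbed map is rich. This proves the claim.

Thus $Z(h)$ is a $C^1$ one-dimensional submanifold without boundary, and $(X,Y)$ is an immersion on it. Suppose $\Gamma(h)$ is bounded. Then it is a circle. By (i), and because $f$ is not rich, $(X,Y)$ is injective on it. Its image is a $C^1$ Jordan curve.

For $\epsilon=\pm1$, let $h_0$ maximize $X+\epsilon Y$ on $\Gamma(h)$. The outward normal there is $(1,\epsilon)$. So the rays from this point in the directions $(-1,0)$ and $(0,-\epsilon)$ enter the interior of the curve. They meet the curve again, at the images of points $h_1$ and $h_2$. The triple $(h_0,h_1,h_2)$ is a corner whose slope has sign $\epsilon$. Hence $f$ is rich, a contradiction. ∎

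The next lemma turns bounded coordinates along an unbounded sequence of connections into vanishing coordinates.

**Lemma 5.** *Let $f$ be prepared, let $E\subset E^s_P$ be a coordinate subspace, and let $J$ be a set of indices. Suppose there are connections $(x^k,y^k)$ such that $x^k\in E$, $\|y^k\|\to\infty$, and $y^k_j$ is bounded for $j\in J$. Then $f$ is a $C^1$-limit of prepared diffeomorphisms having a connection $(x,y)$ with $x\in E$ and $y_j=0$ for all $j\in J$.*

*The same holds with the roles of $x$ and $y$ exchanged.*

*Proof.* After passing to a subsequence, there are $i_k\to\infty$ with $B^{-i_k}y^k\to y^\infty\ne0$. Then $y^\infty_j=0$ for $j\in J$.

The point $z=\varphi_Q(y^\infty)$ is not periodic and does not belong to the compact invariant set $K$. Apply (CL) at $z$, with $\delta$ so small that $\overline\Delta\cap K=\emptyset$. Fix $k$ with $\varphi_Q(B^{-i_k}y^k)\in B(z,\delta/\rho)$. For large $i$ put
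$$z_1=\varphi_Q(B^{-i}y^\infty),\qquad z_2=\varphi_P(A^ix^k).$$
The backward orbit of $z_1$ and the forward orbit of $z_2$ stay near the periodic orbits and avoid $\overline\Delta$. The forward orbit of $z_1$ and the backward orbit of $z_2$ meet $B(z,\delta/\rho)$.

The perturbation given by (CL) equals $f$ near $K$, and has the connection $(A^ix^k,B^{-i}y^\infty)$. It is therefore prepared and has the required property. The last assertion follows by reversing time. ∎

**Proposition 6.** *Every prepared diffeomorphism is a $C^1$-limit of rich ones.*

*Proof.* Suppose that an open set $\mathcal U$ contains a prepared diffeomorphism but no rich one. Lemma 4 applies to every prepared element of $\mathcal U$.

Take any connection $h$. The curve $\Gamma(h)$ is unbounded. Reversing time if necessary, assume that $y$ is unbounded on it. Since $y_{>p}$ is constant there, Lemma 5 gives a prepared $g\in\mathcal U$ with a connection satisfying $y_{>p}=0$. Let $\Gamma$ be the curve of this new connection. It is unbounded, and along it $y_{>p}=0$ and $x_{<p}$ is constant. There are three cases.

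*Case 1: $x$ is unbounded on $\Gamma$.* Apply the reversed form of Lemma 5, with $E=\{y_{>p}=0\}$ and $J=\{j<p\}$. It gives a prepared element of $\mathcal U$ having a connection with $\Pi=0$. This contradicts Lemma 3.

*Case 2: $y$ is unbounded on $\Gamma$, but $Y$ is bounded.* Lemma 5 gives a prepared element of $\mathcal U$ having a connection with $y_{\ge p}=0$. This also contradicts Lemma 3.

*Case 3: $Y$ is unbounded on $\Gamma$.* Then $Y(\Gamma)$ is an unbounded interval. So there are $h_0=(x,y)$ and $h'=(x',y')$ in $\Gamma$ with $Y(h')=b_pY(h_0)\ne0$. They represent distinct orbits, by Lemma 4(i). Put
$$h_1=(x',B^{-1}y'),\qquad h_2^\pm=(x,B^{\pm1}y).$$
Since $y_{>p}=y'_{>p}=0$, the map $\Pi$ is constant on $F=\{h_0,h_1,h_2^+,h_2^-\}$. Moreover $Y(h_1)=Y(h_0)$. If $X(h_1)=X(h_0)$, then $(X,Y)$ is not injective on $F$. Otherwise $(h_0,h_1,h_2^\pm)$ are corners with slopes of opposite signs. Either way $g$ is rich, a contradiction. ∎

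Propositions 2 and 6 prove Theorem A.

## 4. Proof of Theorem B

Work in a chart $\mathbb R^d$ of $M$, with $d\ge4$. Choose points $P,Q$ far apart, and diagonal matrices $A,B$ with entries
$$a_1>1>a_2>\dots>a_d>0,\qquad b_1>\dots>b_{d-1}>1>b_d>0.$$
For small $\delta$, let $U$ be the union of the following four disjoint convex sets:

* $D_P$, the $\delta$-neighbourhood of the triangle with vertices $P$, $P+a_1^{-1}e_1$, $P+e_2$;
* $D_Q$, the $\delta$-neighbourhood of the triangle with vertices $Q$, $Q+b_{d-1}^{-1}e_{d-1}$, $Q+e_d$;
* $O$ and $O'$, the $\delta$-balls about $P+e_1$ and $Q+e_{d-1}$.

Let $f$ be affine with linear part $A$ on $D_P$ and $O$, and with linear part $B$ on $D_Q$ and $O'$, with
$$f(P)=P,\quad f(Q)=Q,\quad f(P+e_1)=Q+e_d,\quad f(Q+e_{d-1})=P+e_2.$$
These embeddings preserve orientation and have images with disjoint closures. By the disc theorem they extend to a diffeomorphism of $M$. It has a cycle of type $(1,d-1)$ in $U$.

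Let $g$ be $C^1$-close to $f$, and consider only orbits contained in $U$. They visit the pieces in the cyclic order $O',D_P,O,D_Q$, and may repeat $D_P$ and $D_Q$. To a visit to $O$ assign the pair $(m,n)$, where $m$ is the number of immediately preceding steps in $D_P$ and $n$ is the number of immediately following steps in $D_Q$. Infinite values are allowed.

For $w\ne0$, let $\iota(w)$ be the least $j$ for which $|w_j|$ is maximal. Let $z\ne z'$ lie in the same piece, with linear part $D$. Then $g(z)-g(z')=(D+E)(z-z')$, where $\|E\|\le\varepsilon$ in the maximum norm and $\varepsilon$ is small. Since the entries of $D$ strictly decrease,
$$\iota(gz-gz')\le\iota(z-z'),\qquad \|gz-gz'\|\ge\big(D_{\iota(z-z')}-\varepsilon\big)\|z-z'\|.\tag{4}$$

Let $z,z'\in O$ be visits with pairs $(m,n)$ and $(m',n')$.

* If $m<m'$, look $m$ steps back. The second coordinates differ by at least $1-a_2-O(\delta)$, and all later coordinates differ by $O(\delta)$. By (4), $\iota(z-z')\le2$.
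* If $n<n'$, look $n$ steps ahead. The $(d-1)$-st coordinates differ by at least $b_{d-1}^{-1}-b_{d-1}^{-2}-O(\delta)$, and all earlier coordinates differ by $O(\delta)$. By (4), $\iota(z-z')\ge d-1$.

Since $d-1>2$, any two visits share $m$ or share $n$. Hence all visits have the same $m$, or all have the same $n$. We treat the first case. The second follows by reversing time and the order of the coordinates.

Suppose that an orbit $\omega$ goes from a hyperbolic periodic orbit $R$ of index $i$ to one, $R'$, of index $i'>i$. By the cone criterion, the maximal invariant set in $U$ has a dominated splitting into lines close to the coordinate axes. In particular, $1\le i<i'\le d-1$.

If the common value $m$ is infinite, no periodic orbit visits $O$. Then $(R,R')=(P_g,Q_g)$.

Suppose $m$ is finite. Then $R\ne P_g$, since an orbit leaving $P_g$ has a visit with $m=\infty$. Also $R\ne Q_g$ and $R'\ne P_g$, because of the indices. So $R$ visits $O$ periodically.

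In the distant past, $\omega$ and $R$ have the same itinerary. Their difference is nearly tangent to $E^u(R)$, so it has $\iota\le i\le d-2$. By (4), this inequality persists as long as the itineraries agree. It forces equal values of $n$ at each common visit to $O$. Each subsequent stay in $D_P$ lasts $m$ steps for both orbits, since $\omega$ does not converge to $P_g$. So the itineraries agree forever, and $R'$ has the same itinerary as $R$.

Let $\chi_j$ be the mean of $\log D_j$ along this periodic itinerary. Since $i'\ge i+1$, we have $\chi_{i+1}\ge-O(\varepsilon)$. The gap $\chi_i-\chi_{i+1}$ is bounded below by a positive constant depending only on $A$ and $B$. By (4), the difference between $\omega$ and $R$ therefore grows exponentially. This is impossible in $U$.

Thus the only cycles of periodic orbits in $U$ join $P_g$ and $Q_g$. By Section 2, any other cycle of transitive hyperbolic sets in $U$ could be perturbed into a cycle in $U$ between a different pair of periodic orbits. So there is no such cycle. Finally, a cycle between two fixed points is not robust, by the Kupka–Smale theorem. ∎

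## 5. Proof of Theorem C

By (LT), it suffices to create a cycle of co-index one, so assume $c\ge2$. Lemma 1 is special to the $C^1$ topology. We replace it by a rescaling of return maps in cross form, in the spirit of [LT].

### 5.1. Preparation

Smooth $f$, perturb it, and restore the cycle as in Section 2. We can keep whichever of (a), (b), (c) was assumed. For (a), a compact component of transverse intersections persists by the implicit function theorem. For (b), we restore the connection inside the strong unstable manifold.

We arrange that the multipliers of $P$ and $Q$ are simple and have distinct moduli, except for conjugate pairs. We also arrange that the logarithms of these distinct moduli, the arguments lying in $(0,\pi)$, and $\pi$ are algebraically independent over $\mathbb Q$. There are then no resonances, and Sternberg's theorem [S] gives $C^\infty$ linearizing charts.

Take $\ell$ even. Put $A$ and $B$ in real Jordan form, ordered by decreasing modulus. Write $A=|A|\Theta$, with $|A|=\operatorname{diag}(a_j)$ and $\Theta$ orthogonal.

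Let $W\cong\mathbb R$ or $\mathbb C$ be the leading unstable eigenspace of $Q$, and let $k=\dim_{\mathbb R}W$. On $W$, the map $B$ is multiplication by a number $\gamma$. Let $w(y)$ be the $W$-component of $y$. Similarly, let $w_P(x)$ be the component of $x$ in the weakest stable eigenspace of $P$.

Put $\mathcal Z=(0,\infty)$ if $k=1$, and $\mathcal Z=\mathbb C^*$ if $k=2$. For every $z\in\mathcal Z$ there are $m,n\to\infty$ such that
$$\Theta^m\to I,\qquad a_v^{-m}\gamma^{-n}\to z.\tag{5}$$
To see this, put $\vartheta=-\log a_v/\log|\gamma|$. The numbers $1$, $\vartheta$, the rotation angles of $\Theta$ divided by $2\pi$, and (if $k=2$) $\vartheta\arg\gamma/2\pi$ are linearly independent over $\mathbb Q$. Choose $m$ by Kronecker's theorem, and let $n$ be the integer nearest to $m\vartheta-\log|z|/\log|\gamma|$.

Write points of the chart at $P$ as $(\xi,x',x'')$, with blocks of dimensions $u,c,d-v$, and put $x=(x',x'')$. Write points of the chart at $Q$ as $(y,\eta)$, with blocks of dimensions $v,d-v$. After a small perturbation, the leading $v\times v$ minor of $DS$ is nonzero. The graph of $S$ then has the form
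$$(\xi,x',\eta)=(\Xi,\Phi,\Upsilon)(x'',y),\qquad \Phi(0,0)=0.$$

Let $C:W\to\mathbb R^c$ be obtained from $\partial_y\Phi(0,0)|_W$ by setting to zero the rows $j$ with $a_j>a_v$. One or two rows remain. After another small perturbation, this block has maximal rank.

Let $|A|'$ be the block of $|A|$ acting on $x'$. Along the sequence (5),
$$(|A|')^{-m}\Big[(A^mx)'-\Phi\big((A^mx)'',B^{-n}y\big)\Big]\longrightarrow\Psi(x)-Cz\,w(y)\tag{6}$$
in $C^1$ on compact sets. Here $\Psi(x)=x'-Lx''$, and $L$ consists of the entries $(i,j)$ of $\partial_{x''}\Phi(0,0)$ with $a_i=a_j$. Indeed, both arguments of $\Phi$ are $O(a_v^m)$, and $\|(|A|')^{-m}\|=a_v^{-m}$. So the nonlinear terms vanish in the limit, and the linear terms converge by (5).

The transverse connections with a given $N$ form a $c$-manifold, on which $x$ and $y$ are local embeddings. We regard $\Psi$ and $w$ as functions on it. We use the following freedom.

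**(∗)** Any $C^\infty$-small change of the functions $x,y$, supported near one transverse connection $h$, is realized by a $C^\infty$-small perturbation of $f$ near one point of its orbit. This perturbation leaves $S$ unchanged.

To obtain it, compose $T_h$ on the two sides with local diffeomorphisms preserving $E^s_P$ and $E^u_Q$.

### 5.2. A criterion

**Lemma 7.** *Let $h_0,h_1$ be transverse connections, possibly equal, at which $d\Psi$ is invertible. Let $z\in\mathcal Z$ satisfy*
$$Cz\,w(h_0)=Cz\,w(h_1)=\Psi(h_0)-\Psi(h_1).\tag{7}$$
*Let $J_i=Cz\,dw\,(d\Psi)^{-1}$, evaluated at $h_i$. Assume that $J_0$ has no eigenvalue of modulus one. Assume also that $J_0$ and $J_0-J_1+J_1J_0$ are invertible on $\operatorname{Im}C$. Let $\nu$ be the number of eigenvalues of $J_0$ of modulus greater than one.*

*Then $f$ is a $C^\infty$-limit of diffeomorphisms having a hyperbolic periodic orbit $R$ of index $v-\nu$ with heteroclinic orbits to and from $Q$. Of the stable eigenvalues of the return map at $R$, exactly $d-v$ tend to zero. The others tend to the inverses of these $\nu$ eigenvalues.*

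*Proof.* Take $m,n$ as in (5). For bounded $a\in\mathbb R^c$, perturb $f$ near $o$ so that $S$ is precomposed with the translation $x'\mapsto x'-(|A|')^ma$. These perturbations tend to $f$ in $C^\infty$.

A *state* $s$ is a point of the graph of $T_{h_0}$ or $T_{h_1}$, near the connection. It has coordinates $(y,\eta)$ at $Q$ and $(\xi,x)$ at $P$. By transversality and the invertibility of $d\Psi$, the functions $(\Psi,\xi,\eta)$ are local coordinates on the states.

The orbit of $s$ reaches a state $s^+$, after $m$ iterates of $A$, one passage near $o$ and $n$ iterates of $B$, if
$$
\begin{aligned}
(|A|')^{-m}\big[(A^mx)'-\Phi(q)\big]-a&=0,\\
\xi-(A|_{E^u_P})^{-m}\,\Xi(q)&=0,\\
\eta^+-(B|_{E^s_Q})^n\,\Upsilon(q)&=0,
\end{aligned}
\qquad\text{where } q=\big((A^mx)'',B^{-n}y^+\big).
$$
These orbit segments meet the support of the perturbation only at the stated passage. This is because $o$ is isolated in the union of $K$ with the orbits of $h_0$ and $h_1$.

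Write the equations as $\mathcal E(s,s^+)=0$. By (6), $\mathcal E$ converges in $C^1$ to
$$\mathcal E_\infty(s,s^+)=\big(\Psi(s)-Cz\,w(s^+)-a,\ \xi(s),\ \eta(s^+)\big).$$
The orbit of $s$ lands in $W^s(Q)$ if the first two equations hold with $y^+=0$. In the limit, these terminal equations are $\Psi(s)=a$ and $\xi(s)=0$.

*The periodic orbit and the orbit to $Q$.* We seek $a$, a state $s_*$ near $h_0$, a state $s_0$ near $h_1$, and states $s_i=s_*+e_i$ for $i<0$. Here $(e_i)$ lies in the Banach space $c_0$ of sequences tending to zero. We impose
$$\mathcal E(s_*,s_*)=0,\qquad \mathcal E(s_i,s_{i+1})-\mathcal E(s_*,s_*)=0\quad(i<0),$$
and the terminal equations for $s_0$. These define maps between Banach spaces that converge in $C^1$. By (7), the limit system has the solution
$$a=\Psi(h_1),\qquad s_*=h_0,\qquad e_i=0,\qquad s_0=h_1.$$
If its derivative there is onto, the surjective form of the implicit function theorem gives nearby solutions for large $m,n$.

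The $\xi$- and $\eta$-equations independently prescribe the variations of $\xi$ and $\eta$ at all states. So it suffices to consider the $\Psi$-components. Denote their variations by $\dot s_*,\dot s_0,\dot e_i$. The linearized expressions are
$$(I-J_0)\dot s_*-\dot a,\qquad \dot s_0-\dot a,\qquad \dot e_i-J_0\dot e_{i+1}\ \ (i\le-2),\qquad \dot e_{-1}+J_0\dot s_*-J_1\dot s_0.$$

The operator $(\dot e_i)\mapsto(\dot e_i-J_0\dot e_{i+1})$ is invertible on $c_0(\mathbb Z)$, because $J_0$ has no eigenvalue of modulus one. It is therefore onto on each half-line. So the first three expressions can be given arbitrary values.

Without changing those values, we may add any $e\in\ker J_0$ to $\dot e_{-1}$. We may also add any $b\in\operatorname{Im}C$ to $\dot s_*$, while adding $(I-J_0)b$ to $\dot a$ and $\dot s_0$. The last expression then changes by
$$e+(J_0-J_1+J_1J_0)b.$$
Our hypotheses give $\mathbb R^c=\ker J_0\oplus\operatorname{Im}C$, and show that this change is arbitrary. The derivative is onto.

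Thus $s_*$ gives a periodic orbit $R$, and $(s_i)$ gives an orbit from $R$ to $Q$.

*The orbit from $Q$.* With these $a$ and $s_*$, solve $\mathcal E(s_i,s_{i+1})=0$ for $i\ge0$, with $\eta(s_0)=0$ and $(s_i-s_*)\in c_0$. The limit system has the constant solution $h_0$. Its derivative is onto, by the same half-line argument. This gives an orbit from $Q$ to $R$.

*The index.* The eigenvalues of the return map at $R$ are the roots of $\det(\partial_1\mathcal E+\zeta\,\partial_2\mathcal E)$. This polynomial converges to $\zeta^{d-v}\det(I-\zeta J_0)$. The remaining assertions follow from Rouché's theorem. ∎

### 5.3. Applying the criterion

After a small perturbation that keeps its orbit, any given connection is transverse. Below we change values and derivatives at connections using (∗).

**Step 1.** *Suppose $Cz\,w(h)=0$ for some connection $h$ and some $z\in\mathcal Z$. Then we obtain a cycle of co-index $\operatorname{rank}C$ between $Q$ and an orbit of smaller index.*

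Take $h_0=h_1=h$. Perturb derivatives so that $d\Psi$ is invertible and $J_0$ is invertible on $\operatorname{Im}C$. Multiply $z$ by a large positive number, so that all nonzero eigenvalues of $J_0$ have modulus greater than one. Since $J_0-J_1+J_1J_0=J_0^2$, Lemma 7 applies.

This proves case (b), where $k=1$ and $w(h)=0$. It also gives a cycle of co-index one whenever $k=2$ and $\operatorname{rank}C=1$, because we can then choose $z$ with $zw(h)\in\ker C$.

**Step 2: case (c).** Here $c=k=2$, and by Step 1 we may assume $\operatorname{rank}C=2$. Then $\Psi=x'\in\mathbb C$, and $A$ acts on $x'$ as multiplication by a number $\lambda$ with $|\lambda|<1$ and $\arg\lambda\notin\pi\mathbb Q$.

Choose a transverse connection $h_0=(x,y)$ at which $\Psi\ne0$, $w\ne0$ and $d\Psi$ is invertible. Put $\omega=dw\,(d\Psi)^{-1}$. Write the real-linear map $\omega C$ as $\zeta\mapsto\alpha\zeta+\beta\bar\zeta$. We may assume that $\alpha\beta\ne0$ and $|\alpha|\ne|\beta|$.

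Take $h_1=(A^{-j}x,y)$. Then (7) holds with
$$z_j=C^{-1}\big((1-\lambda^{-j})\Psi(h_0)\big)\big/\,w(h_0).$$
As $j\to\infty$, we have $|z_j|\to\infty$, and the arguments of $z_j$ accumulate everywhere on the circle.

The operator $J_0$ is conjugate to $z_j\omega C$. When $z\alpha>0$, the eigenvalues of $z\omega C$ are $|z|(|\alpha|\pm|\beta|)$. So we can fix a large $j$ for which $J_0$ has two real eigenvalues with distinct moduli, both greater than one.

Since $J_1=J_0\lambda^j$, we have
$$J_0-J_1+J_1J_0=J_0\,(1-\lambda^j+\lambda^jJ_0).$$
The polynomial $t\mapsto\det(1-\lambda^j+t\lambda^jJ_0)$ is nonzero at $t=0$. So the operator is invertible after multiplying $dw$ by a suitable real number close to one.

Lemma 7 gives a cycle of co-index two between some orbit $R$ and $Q$. The weakest stable multiplier of $R$ is real and simple, and no other multiplier has its modulus. Prepare this new cycle as in Section 5.1. It has $k=2$ and $\operatorname{rank}C=1$, so Step 1 gives a cycle of co-index one.

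**Step 3: case (a).** By Steps 1 and 2, applied to $f$ and to $f^{-1}$, we may assume the following:

* neither $w$ nor $w_P$ vanishes on the given compact component;
* $\operatorname{rank}C=k$;
* $a_{u+1}>a_v$, since equality is case (c) for $f^{-1}$.

Let $H$ be the manifold of connections, with one fixed $N$, that represent the compact component. It is compact modulo the shift $(A,B)$. Hence $|w_P|:H\to(0,\infty)$ is proper.

Perturb so that $d\Psi$ is invertible somewhere on $H$. By Sard's theorem, the map $H\to\mathbb R^c/\operatorname{Im}C$ induced by $\Psi$ has a nonempty regular level set. Let $\Gamma$ be one of its components. Since $a_{u+1}>a_v$, the function $w_P$ is constant on $\Gamma$. Therefore $\Gamma$ is a compact $k$-manifold without boundary, and its points represent distinct orbits. In particular, we can use (∗) near one point of $\Gamma$ without affecting the rest of $\Gamma$.

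On $\Gamma$ write $\Psi=\mathrm{const}+C\psi$, with $\psi:\Gamma\to W$. Let $h_0$ maximize $(\operatorname{sign}w)\psi$ if $k=1$, and $\operatorname{Re}\psi$ if $k=2$. By (∗), we may assume that the maximum is unique and that $w|_\Gamma$ is a local diffeomorphism at $h_0$.

The map $w:\Gamma\to W$ has degree zero modulo two. So there is $h_1\ne h_0$ in $\Gamma$ with $w(h_1)=w(h_0)$. By the choice of $h_0$,
$$z=\frac{\psi(h_0)-\psi(h_1)}{w(h_0)}$$
belongs to $\mathcal Z$, and (7) holds.

At $h_0$, the polynomial $\det(d\Psi-\zeta\,Cz\,dw)$ is a nonzero multiple of $\det\big((d\psi-\zeta z\,dw)|_{T\Gamma}\big)$. It has degree $k$, and it vanishes at $\zeta=0$ because $h_0$ is a critical point of $\psi$.

Perturb derivatives slightly so that $d\Psi$ is invertible at $h_0$ and $h_1$. Then $\det(I-\zeta J_0)$ has degree $k$ and a root near zero. So $J_0$ is invertible on $\operatorname{Im}C$ and has an eigenvalue of modulus greater than one.

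Rescale $dw$ slightly at $h_0$ to remove eigenvalues of modulus one. Then rescale it slightly at $h_1$ to make $J_0-J_1(I-J_0)$ invertible on $\operatorname{Im}C$. This is possible because the determinant of $J_0-tJ_1(I-J_0)$ on $\operatorname{Im}C$ is nonzero at $t=0$.

Lemma 7 now gives a cycle with $Q$ of co-index $\nu$, where $1\le\nu\le k$. If $\nu=2$, then $k=2$ and Step 2 applies to this cycle. In every case we obtain a cycle of co-index one, and (LT) completes the proof. ∎
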